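# Schur positivity and *e*-positivity for the chromatic functions of cyclic Nakayama algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellzey, and Alexandersson and Panova, extended the chromatic quasisymmetric function of Shareshian and Wachs from Dyck paths to periodic Dyck paths, that is, from linear to cyclic Nakayama algebras. They conjectured that it remains $e$-positive. In this article we prove that it is always Schur positive and Schur unimodal over $\mathbb N[q]$, even after division by $q$-factorials determined by the $1$-regular simple modules. We also give an explicit expansion into elementary symmetric functions whose terms are positive for every real $q>0$. We first read the top boundary of the Auslander–Reiten quiver as a product of operators from the affine Hecke algebra, and then compute its trace in two ways.

## 1. Introduction

Let $A$ be a Nakayama algebra with $n$ simple modules and Kupisch series $(c_0,\dots,c_{n-1})$, where all $c_i\le n$. Let $\Gamma_A$ be the directed graph on $\mathbb Z/n$ with an arc $i\to i+j$ for $1\le j<c_i$. A colouring $\kappa$ of $\Gamma_A$ by positive integers is *proper* if the two ends of each arc have different colours. Equivalently, the composition factors of each indecomposable module have distinct colours. Set
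$$X_A(x;q)=\sum_{\kappa\text{ proper}}q^{\operatorname{asc}\kappa}\prod_{i\in\mathbb Z/n}x_{\kappa(i)},$$
where $\operatorname{asc}\kappa$ counts the arcs $i\to j$ with $\kappa(i)<\kappa(j)$.

For linear $A$ this is the function of Shareshian and Wachs [SW] attached to a Dyck path. It is Schur positive over $\mathbb N[q]$ by [Ga, SW], and Schur unimodal by [BC, GP] and the hard Lefschetz theorem. Hikita [Hi1] showed that its coefficients in the basis $e_\lambda$ are non-negative for all real $q>0$, which proves the Stanley–Stembridge conjecture.

For general $A$, the graphs $\Gamma_A$ are the circular indifference digraphs of Ellzey [El], also studied by Alexandersson and Panova [AP]. Both papers show that $X_A$ is symmetric, and conjecture that its $e$-coefficients are unimodal polynomials in $\mathbb N[q]$. The case $q=1$ goes back to Stanley [St, Section 5]. The conjecture predicts that the two theorems above survive on the circle:

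1. Is $X_A$ Schur positive and Schur unimodal over $\mathbb N[q]$?
2. Is $X_A$ $e$-positive for every real $q>0$?

We answer both questions affirmatively for all $A$. We do not prove the conjecture in its coefficientwise form in the basis $e_\lambda$, and we do not use that form for ordinary Dyck paths.

We phrase our results using the dictionary of Marczinzik, Rubey and Stump [MRS]. They view the top boundary of the Auslander–Reiten quiver as a possibly periodic Dyck path, so that properties of the algebra become conditions on its steps. We attach an operator to each step. Their description of the $1$-regular simple modules tells us which steps can be grouped together.

Section 2 recalls this dictionary and the results on affine Hecke algebras that we need. Section 3 answers the first question (Theorem 3.1) and proves an identity for a deformation of $X_A$ (Theorem 3.2). Section 4 degenerates this identity to answer the second question (Theorem 4.2). Table 1 lists small cases, in the notation of Section 2.2.

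| Kupisch series | $1$-regular simples | $\bar X_A$ |
|---|---|---|
| $(2,1)$ | $S_0$ | $[2]e_2$ |
| $(2,2,1)$ | none | $[3]e_3+e_{21}$ |
| $(2,2,2)$ | none | $3[2]e_3$ |
| $(2,2,2,2)$ | none | $4[3]e_4+2e_{22}$ |
| $(3,2,3,2)$ | none | $4[2]^2e_4+2e_{31}$ |
| $(4,3,3,2)$ | $S_2$ | $[2]([4]+4[2])e_4$ |

*Table 1. Chromatic functions of some small Nakayama algebras.*

Several ingredients have predecessors. Operators along a Dyck path are due to Carlsson and Mellit [CM], and the use of Hecke algebra characters for such positivity questions goes back to Haiman [Ha]. For ordinary Dyck paths, affine Hecke algebras, the affine Grassmannian and Macdonald theory were applied in [Hi2], [Ka] and [GMRWW], respectively. For these paths Theorem 4.2 is Hikita's formula in another normalisation.

On the circle, the directed cycles were settled in [El, AP]. Tom and Vailaya [TV] used traces of matrices to prove $e$-positivity at $q=1$ for graphs obtained by identifying the two end vertices of a unit interval graph. We also recall an announcement by Vailaya of the whole case $q=1$, based on comparing two transfer matrices. We have not been able to consult it, and claim no priority for that case. We know of no earlier answer to the first question, or to the second for $q\ne1$.

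## 2. Preliminaries

### 2.1. Nakayama algebras and periodic Dyck paths

We regard a Kupisch series as an $n$-periodic sequence of integers with $1\le c_i\le n$ and $c_{i+1}\ge c_i-1$. If some $c_i$ equals $1$, the algebra is a product of linear Nakayama algebras. We write $K_m$ for the hereditary algebra with Kupisch series $(m,m-1,\dots,1)$.

We lift $\Gamma_A$ to $\mathbb Z$, with arcs $i\to j$ for $i<j<i+c_i$. Colourings of $\Gamma_A$ are then $n$-periodic colourings of $\mathbb Z$. Since $i+c_i$ increases weakly with $i$, we have:

(2.1) *The in-neighbours of a vertex are pairwise adjacent, and so are its out-neighbours.*

The periodic Dyck path of $A$ is the following word. List letters $U_j$ for $j\in\mathbb Z$ in increasing order. Insert $D_i$ between $U_{i+c_i-1}$ and $U_{i+c_i}$, keeping the $D_i$ in increasing order. We say that $i$ *enters* at $U_i$, *leaves* at $D_i$, and is *active* in between.

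At any point the active vertices form an interval with at most $n$ elements. If non-empty, this interval lists the composition factors of the module at that point of the top boundary. The in-neighbours of $j$ are exactly the vertices that are active just before $U_j$. Their number is $d_j-1$, where $(d_j)$ is the coKupisch series.

A simple module $S$ is *$1$-regular* if $\operatorname{pd}S=1$, $\operatorname{Hom}_A(S,A)=0$ and $\dim\operatorname{Ext}^1_A(S,A)=1$.

**Proposition 2.1** ([MRS, Section 3.1]). *The module $S_i$ is $1$-regular if and only if $c_i-c_{i+1}=d_{i+1}-d_i=1$.*

In terms of the path, this says that $U_iU_{i+1}$ and $D_iD_{i+1}$ both occur as consecutive letters. Join $i$ and $i+1$ whenever $S_i$ is $1$-regular, and call the resulting intervals *clusters*. They are finite, because $(c_i)$ is periodic. A cluster enters in one run of consecutive letters $U$ and leaves in one run of consecutive letters $D$. For example, $K_m$ has one cluster per period, of size $m$.

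### 2.2. Colourings and their deformation

Put $q=v^2$ and $[d]=(v^d-v^{-d})/(v-v^{-1})$ for $d\in\mathbb Z$, and let $[m]!=[1]\cdots[m]$. Let $\mathcal U$ be the set of finite sums of elements $[d]$ with $d\ge1$, including $0$. It is closed under products. A Laurent polynomial in $v$ whose exponents all have the same parity lies in $\mathcal U$ if and only if its coefficients of that parity are non-negative, symmetric about $0$ and unimodal.

Let $E=\sum_{i=0}^{n-1}(c_i-1)$ be the number of arcs of $\Gamma_A$, and set
$$\bar X_A=v^{-E}X_A,\qquad [A]!=\prod[m]!,$$
where $m$ runs over the sizes of the clusters in one period. In $\bar X_A$ an ascending arc has weight $v$ and a descending arc has weight $v^{-1}$.

Fix $N\ge\max(n,2)$, and let $\mathbb K=\mathbb Q(v,\xi_1,\dots,\xi_N,\mu_1,\dots,\mu_N)$. For distinct colours $a,b\in\{1,\dots,N\}$ define
$$\beta(a,b)=\frac{v(\xi_b-\xi_a)}{\xi_b-q\xi_a},\qquad \gamma(b,a)=\beta(a,b)^{-1}.$$
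The *deformed chromatic function* is
$$J_A=\sum_{\kappa}\ \prod_{i}\mu_{\kappa(i)}\prod_{i\to j}\beta\big(\kappa(i),\kappa(j)\big),$$
summed over the proper colourings of $\Gamma_A$ with colours at most $N$.

By the *separating limit* we mean the substitution $\xi_a=\tau^a$ followed by $\tau\to\infty$. In this limit both $\beta(a,b)$ and $\gamma(a,b)$ tend to $v$ if $a<b$, and to $v^{-1}$ if $a>b$. Hence $J_A$ tends to $\bar X_A(\mu_1,\dots,\mu_N)$.

Let $I$ be a set of $m$ colours. By [Ma1, III (1.4)], summing over all orderings $(b_1,\dots,b_m)$ of $I$ gives
$$\sum\prod_{i<j}\gamma(b_i,b_j)=[m]!,\qquad\text{and hence}\qquad \sum\prod_{i<j}\beta(b_i,b_j)=[m]!\prod_{a\ne b\in I}\beta(a,b).\tag{2.2}$$
The last product runs over ordered pairs. We put $\varepsilon_m=J_{K_m}/[m]!$ and $\varepsilon_\lambda=\prod_j\varepsilon_{\lambda_j}$. The separating limit of $\varepsilon_m$ is $e_m(\mu_1,\dots,\mu_N)$.

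### 2.3. Some properties of the affine Hecke algebra

The extended affine Hecke algebra $H$ of $GL_N$ over $\mathbb Q(v)$ is generated by $T_1,\dots,T_{N-1}$ and $\pi^{\pm1}$. The relations are the braid relations together with
$$(T_i-q)(T_i+1)=0,\qquad T_{i+1}\pi=\pi T_i\quad(i\le N-2),\qquad T_1\pi^2=\pi^2T_{N-1}.$$
We use the Kazhdan–Lusztig basis $(C'_w)$, for which $C'_{s_i}=v^{-1}(1+T_i)$ and $\pi C'_w=C'_{\pi w}$.

For a composition $\alpha=(\alpha_1,\dots,\alpha_t)$ of some $k\le N$, put
$$\mathfrak S_\alpha=\mathfrak S_{\alpha_1}\times\dots\times\mathfrak S_{\alpha_t}\times\mathfrak S_{N-k},\qquad [\alpha]!=[\alpha_1]!\cdots[\alpha_t]!\,[N-k]!.$$
Let $w_\alpha$ be the longest element of $\mathfrak S_\alpha$, and let $C_\alpha=C'_{w_\alpha}=v^{-\ell(w_\alpha)}\sum_{w\in\mathfrak S_\alpha}T_w$. Then $C_\alpha/[\alpha]!$ is an idempotent. For an $H$-module $M$ we write
$$M_\alpha=C_\alpha M=\{x\in M: T_ix=qx\text{ for all }s_i\in\mathfrak S_\alpha\}.$$

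Let $\mathcal M=HC_\emptyset$, where $\mathfrak S_\emptyset=\mathfrak S_N$. We call the Kazhdan–Lusztig basis elements lying in $\mathcal M$ *canonical*. Each $\mathcal M_\alpha$ is spanned by the canonical elements it contains.

We need two deeper results. For weakly decreasing $\lambda\in\mathbb Z^N$, let $s_\lambda$ denote the irreducible character of $GL_N$ of highest weight $\lambda$.

**Theorem 2.2** (Bernstein, Lusztig [Lu], Xi [Xi]; see also [Bl]). *The centre $Z$ of $H$ can be identified with the ring of symmetric Laurent polynomials in $N$ variables in such a way that the following hold.*

1. *For $1\le m\le N$ we have $C_\emptyset\pi^mC_\emptyset=[m]!\,[N-m]!\,e_mC_\emptyset$.*
2. *There is a set $B$ of $N!$ canonical elements such that $(\lambda,b)\mapsto s_\lambda b$, for $b\in B$, is a bijection onto the set of all canonical elements.*

The first item is the minuscule case of Lusztig's theorem that $s_\lambda C_\emptyset$ is the canonical element of the double coset indexed by $\lambda$. The second is the factorisation theorem for the lowest two-sided cell. It shows that $\mathcal M$ is a free $Z$-module with basis $B$.

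**Theorem 2.3** ([BBD, 6.2.5 and 6.2.10]). *Suppose that $\mathfrak S_{\alpha'}\subseteq\mathfrak S_\alpha$, and let $b\in\mathcal M_{\alpha'}$ be canonical. Then $C_\alpha b/[\alpha']!$ is a linear combination of canonical elements with coefficients in $\mathcal U$.*

This is the decomposition theorem together with the relative hard Lefschetz theorem. They are applied to the intersection cohomology complex of $b$ and the projection from the partial affine flag variety of type $\alpha'$ to that of type $\alpha$.

## 3. The trace of a periodic Dyck path

This section is devoted to the following two theorems.

**Theorem 3.1.** *For every Nakayama algebra $A$ as above, $\bar X_A/[A]!$ is a linear combination of Schur functions with coefficients in $\mathcal U$. In particular, the Schur coefficients of $X_A(x;q)$ lie in $\mathbb N[q]$ and are palindromic and unimodal, with common centre $E/2$.*

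**Theorem 3.2.** *If $\bar X_A=\sum_\lambda p_\lambda e_\lambda$, then $J_A=\sum_\lambda p_\lambda\varepsilon_\lambda$.*

### 3.1. Description in terms of canonical elements

Let $M$ be an $H$-module. For $|\alpha|+m\le N$ define
$$\mathsf U_m=\frac{C_\alpha}{[(\alpha,m)]!}:M_{(\alpha,m)}\to M_\alpha,\qquad \mathsf D_m=\pi^m:M_\alpha\to M_{(m,\alpha)}.$$
The second map is well defined because conjugation by $\pi^m$ carries $\mathfrak S_{(\alpha,N-|\alpha|-m,m)}\subseteq\mathfrak S_\alpha$ to $\mathfrak S_{(m,\alpha)}$, sending simple reflections to simple reflections.

In the path of $A$, regard the entry of a cluster as a single step, and likewise its exit. Label each point between two steps by the sizes of the active clusters, read from left to right. The entry of a cluster of size $m$ changes the label $\alpha$ to $(\alpha,m)$, and its exit changes $(m,\alpha)$ to $\alpha$.

Fix a point, with label $\alpha$. Replace the steps of the following period by the corresponding operators $\mathsf U_m$ and $\mathsf D_m$, keeping their order. Their product is an endomorphism $\mathsf W_A$ of $M_\alpha$.

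**Proposition 3.3.** *The $Z$-module $\mathcal M_\alpha$ is free of finite rank. The trace $P_A\in Z$ of $\mathsf W_A$ on it is a $\mathcal U$-linear combination of the $s_\lambda$.*

*Proof.* Since $\mathcal M$ is free over the domain $Z$, we have $(T_i-q)s_\lambda b=0$ if and only if $(T_i-q)b=0$. By Theorem 2.2(2), the canonical elements of $\mathcal M_\alpha$ are therefore the $s_\lambda b$ with $b\in B\cap\mathcal M_\alpha$. Thus $B\cap\mathcal M_\alpha$ is a $Z$-basis of $\mathcal M_\alpha$.

The operators $\mathsf U_m$ and $\mathsf D_m$ are $Z$-linear. The operator $\mathsf D_m$ maps canonical elements to canonical elements, and Theorem 2.3 applies to $\mathsf U_m$. Hence their matrices in these bases have entries in $\sum_\lambda\mathcal U s_\lambda$. This set is closed under sums and products, because a product of irreducible characters is a sum of irreducible characters. So it contains the trace. ∎

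### 3.2. Description in terms of colourings

Let $F$ be the space of $\mathbb K$-valued functions on the orderings $a=(a_1,\dots,a_N)$ of the colours. Put
$$y_b=\mu_b\prod_{a\ne b}\beta(a,b).$$
We let $H$ act on $F$ by
$$(C'_{s_i}f)(a)=\gamma(a_i,a_{i+1})f(a)+\gamma(a_{i+1},a_i)f(as_i),\qquad (\pi f)(a)=y_{a_1}f(a_2,\dots,a_N,a_1),$$
where $as_i$ arises from $a$ by exchanging the entries in positions $i$ and $i+1$.

The first formula is the Demazure–Lusztig operator, restricted to the orbit of $(\xi_1,\dots,\xi_N)$. It satisfies the quadratic and braid relations, and
$$(C_\alpha f)(a)=\sum_{w\in\mathfrak S_\alpha}f(aw)\prod\gamma\big((aw)_i,(aw)_j\big).\tag{3.1}$$
Here the product runs over the pairs $i<j$ belonging to the same factor of $\mathfrak S_\alpha$; see [Ma2, Sections 4.3 and 5.5]. The relation $T_{i+1}\pi=\pi T_i$ is immediate. The relation $T_1\pi^2=\pi^2T_{N-1}$ holds because $y_{a_1}y_{a_2}$ is symmetric in $a_1$ and $a_2$.

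Since $\gamma(a,b)+\gamma(b,a)=[2]$, we have $T_if=qf$ if and only if $f(as_i)=f(a)$ for all $a$. Thus $F_\alpha$ is the space of functions of tuples $(I_1,\dots,I_t)$ of disjoint sets of colours with $|I_j|=\alpha_j$. In particular, $F_\emptyset$ consists of the constants.

**Lemma 3.4.** *The trace of $\mathsf W_A$ on $F_\alpha$ equals $J_A/[A]!$.*

*Proof.* Write $S=I_1\cup\dots\cup I_t$. The definition of $\pi$ and Equations (2.2) and (3.1) give
$$(\mathsf D_mf)(I,I_1,\dots,I_t)=f(I_1,\dots,I_t)\prod_{b\in I}y_b,$$
$$(\mathsf U_mf)(I_1,\dots,I_t)=\sum_{\substack{|I|=m\\ I\cap S=\emptyset}}f(I_1,\dots,I_t,I)\prod_{b\in I,\ a\notin S\cup I}\beta(a,b)^{-1}.$$

Expand the trace as a sum of products of matrix entries. A term assigns disjoint colour sets to the active clusters at each point of the period, with the same tuple at both ends. A cluster keeps its set as long as it is active. So the terms correspond to the $n$-periodic assignments of colour sets to clusters in which adjacent clusters receive disjoint sets.

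Modulo $n$, each cluster enters once and leaves once. Suppose that it carries the set $I$, and that $S$ is the set of colours active just before its entry. Its two steps together contribute
$$\prod_{b\in I}\mu_b\ \prod_{a\in S,\ b\in I}\beta(a,b)\ \prod_{a\ne b\in I}\beta(a,b).\tag{3.2}$$

Now consider the terms of $J_A$ that give rise to this assignment. The arcs ending in our cluster come from the vertices active just before its entry and from the earlier vertices of the cluster itself. By (2.2), summing over the ways of distributing $I$ among its $m$ vertices gives $[m]!$ times (3.2). These sums are independent for different clusters, and the claim follows. ∎

**Lemma 3.5.** *The constant function $\mathbf 1$ generates $F$ as a module over $\mathbb K\otimes H$.*

*Proof.* Let $\delta_a$ be the indicator function of the ordering $a$, and put $u_a=q^{\operatorname{inv}(a)}\delta_a$. Let $g$ be a product of factors $\pi$ and $v^{-1}C'_{s_i}$. The coordinates of $g\mathbf 1$ in the basis $(u_a)$ are polynomials in $v^{\pm1}$, the $\gamma(a,b)$ and the $y_b$.

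The elements $v$, $\xi_a$ and $y_b$ are algebraically independent. We may therefore take the separating limit with the $y_b$ fixed, and then set $y_b=q^{2b-N-1}$. It suffices to find $N!$ vectors $g\mathbf 1$ whose determinant is non-zero after these two operations.

Moving a last letter $b$ to the front changes the number of inversions by $2b-N-1$. Hence we now have $\pi u_a=u_{(a_N,a_1,\dots,a_{N-1})}$. If $a_i<a_{i+1}$, then $v^{-1}C'_{s_i}$ sends both $u_a$ and $u_{as_i}$ to $u_a+q^{-1}u_{as_i}$. Finally, $\mathbf 1=\sum_aq^{-\operatorname{inv}(a)}u_a$.

So all coordinates lie in $\mathbb Z[q^{-1}]$. Modulo $q^{-1}$, the vector $\mathbf 1$ is $u_{(1,\dots,N)}$, the operator $\pi$ rotates an ordering, and $v^{-1}C'_{s_i}$ sorts the entries in positions $i$ and $i+1$.

These moves reach every ordering. Indeed, read the orderings cyclically, so that a letter may jump over its right neighbour whenever that neighbour is smaller. The letter $N$ can then be carried to any place. By induction, the letters $1,\dots,N-1$ can be brought into any cyclic order, since $N$ can be moved away whenever it separates two letters that are to be exchanged. We finish by putting $N$ in its place and rotating.

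Thus for each $a$ there is a product $g$ with $g\mathbf 1\equiv u_a$. The determinant of these vectors is congruent to $1$ modulo $q^{-1}$. ∎

**Lemma 3.6.** *There is a $\mathbb Q(v)$-algebra homomorphism $\varphi:Z\to\mathbb K$ such that $\varphi(P_A)=J_A/[A]!$ for all $A$ with at most $N$ simple modules. It satisfies $\varphi(e_m)=\varepsilon_m$ for $1\le m\le N$.*

*Proof.* The centre preserves the line $F_\emptyset=\mathbb K\mathbf 1$, so it acts on this line by a homomorphism $\varphi$. The map $x\mapsto x\mathbf 1$ induces a homomorphism of $H$-modules
$$\mathbb K\otimes_Z\mathcal M\to F.$$
Its image contains $C_\emptyset\mathbf 1=[N]!\,\mathbf 1$, so it is surjective by Lemma 3.5. Both sides have dimension $N!$, and hence it is bijective.

Applying the idempotents $C_\alpha/[\alpha]!$, we obtain isomorphisms $\mathbb K\otimes_Z\mathcal M_\alpha\cong F_\alpha$ that commute with all $\mathsf U_m$ and $\mathsf D_m$. The first claim now follows from Lemma 3.4.

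In particular, $\mathcal M_\emptyset$ has rank one. For $A=K_m$ and the point with empty label we have $\mathsf W_A=\mathsf U_m\mathsf D_m$, and Theorem 2.2(1) gives $\mathsf U_m\mathsf D_mC_\emptyset=e_mC_\emptyset$. Thus $P_{K_m}=e_m$, and $\varphi(e_m)=J_{K_m}/[m]!=\varepsilon_m$. ∎

*Proof of Theorems 3.1 and 3.2.* Write $P_A$ as a polynomial in $e_1,\dots,e_N$ and $e_N^{-1}$. By Lemma 3.6,
$$J_A=[A]!\cdot P_A\big|_{e_m\mapsto\varepsilon_m}.\tag{3.3}$$
In the separating limit this becomes
$$\bar X_A(\mu_1,\dots,\mu_N)=[A]!\cdot P_A(\mu_1,\dots,\mu_N).\tag{3.4}$$
This holds for every $N\ge\max(n,2)$, which recovers the symmetry of $\bar X_A$. Moreover, a symmetric function of degree $n$ is determined by its restriction to $N$ variables.

Theorem 3.2 follows by comparing (3.3) and (3.4). The left side of (3.4) is a homogeneous polynomial of degree $n$, so only partitions of $n$ occur in the expansion of $P_A$ into the $s_\lambda$. Proposition 3.3 now gives the first statement of Theorem 3.1. The second follows because $[A]!\in\mathcal U$ and all exponents of $v$ in $\bar X_A$ are congruent to $E$ modulo $2$. ∎

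## 4. The expansion into elementary symmetric functions

**Definition 4.1.** A proper colouring $\kappa$ of $\Gamma_A$ is *admissible* if every vertex of colour $a\ge2$ has an in-neighbour of colour $a-1$.

By (2.1), this in-neighbour is unique, and distinct vertices of colour $a$ have distinct such in-neighbours. Hence the numbers of vertices of $\Gamma_A$ with colours $1,2,3,\dots$ form a partition of $n$. We call its conjugate $\lambda(\kappa)$ the *shape* of $\kappa$.

For an arc $i\to j$ we call $\delta=\kappa(j)-\kappa(i)$ its *jump*. The *weight* of an admissible colouring of shape $\lambda$ is
$$\operatorname{wt}(\kappa)=\prod_j[\lambda_j]\ \prod_{\text{arcs with }\delta\ne1}\frac{[\delta]}{[\delta-1]}.$$
No jump is zero. So $\delta$ and $\delta-1$ have the same sign in every factor, and $\operatorname{wt}(\kappa)>0$ for all real $v>0$.

**Theorem 4.2.** *For every Nakayama algebra $A$ as above,*
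$$X_A(x;q)=q^{E/2}\sum_{\kappa\text{ admissible}}\operatorname{wt}(\kappa)\,e_{\lambda(\kappa)}.$$

*Proof.* Let $r,w_1,\dots,w_N$ be new indeterminates, and put $\rho=(r-q)/(v(r-1))$. In Theorem 3.2 we substitute
$$\xi_a=r^a,\qquad\mu_1=w_1,\qquad\mu_a=\rho\,w_a\quad(a\ge2),$$
and let $r$ tend to $q$.

An arc with jump $\delta$ now has weight $v(r^\delta-1)/(r^\delta-q)$. For $\delta=1$ this equals $\rho^{-1}$. For $\delta\ne1$ it tends to $[\delta]/[\delta-1]$.

By (2.1), in a proper colouring each vertex is the head of at most one arc with jump $1$, and such a head has colour at least $2$. The term of $\kappa$ in $J_A$ therefore contains the factor $\rho^z$, where $z$ counts the vertices of colour $a\ge 2$ without an in-neighbour of colour $a-1$. Since $\rho$ tends to $0$, exactly the admissible colourings survive. All of them use colours at most $n\le N$, so
$$J_A\longrightarrow\sum_{\kappa\text{ admissible}}\ \prod_iw_{\kappa(i)}\prod_{\delta\ne1}\frac{[\delta]}{[\delta-1]}.\tag{4.1}$$

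For $K_m$, induction along the vertices shows that the only admissible colouring is $1,2,\dots,m$. The arcs ending at the vertex of colour $b\ge2$ have jumps $1,\dots,b-1$, and together they contribute $[b-1]$. Thus $J_{K_m}$ tends to $[m-1]!\,w_1\cdots w_m$, and
$$\varepsilon_m\longrightarrow\frac{w_1\cdots w_m}{[m]}.$$

Put $w^{(\lambda)}=\prod_j(w_1\cdots w_{\lambda_j})$. Different partitions give different monomials, and $\prod_iw_{\kappa(i)}=w^{(\lambda(\kappa))}$ for admissible $\kappa$. By Theorem 3.2, the right side of (4.1) equals
$$\sum_\lambda p_\lambda\,\frac{w^{(\lambda)}}{\prod_j[\lambda_j]}.$$
Comparing coefficients shows that $p_\lambda$ is the sum of the weights of the admissible colourings of shape $\lambda$. ∎

**Example 4.3.** Let $A$ have Kupisch series $(3,2,3,2)$. The arcs of $\Gamma_A$ are $0\to1\to2\to3\to0$, together with $0\to2$ and $2\to0$.

The admissible colourings of shape $(4)$ are the four rotations of $(1,2,3,4)$. Each has the jumps $2,-2,-3$ besides those equal to $1$, and so has weight
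$$[4]\cdot[2]\cdot\frac{[2]}{[3]}\cdot\frac{[3]}{[4]}=[2]^2.$$
The remaining admissible colourings are $(3,1,2,1)$ and $(2,1,3,1)$, of shape $(3,1)$ and weight $1$. Hence
$$\bar X_A=4[2]^2e_4+2e_{31}=(4[3]+6)\,s_{1111}+2\,s_{211},$$
in agreement with Theorem 3.1.

**Example 4.4.** Let $A$ be cyclic with radical square zero, so that $\Gamma_A$ is a directed cycle. An admissible colouring cuts the cycle into runs $1,2,\dots,m$ with $m\ge2$, and each run contributes $[m-1]e_m$. This recovers the formula for cycles in [El, AP].

We end with two consequences of Theorem 4.2.

**Corollary 4.5.** *The coefficient of $e_\lambda$ in $X_A(x;q)$ is positive for all real $q>0$ if $\Gamma_A$ has an admissible colouring of shape $\lambda$. Otherwise it is the zero polynomial. In particular, $X_A(x;q)$ is $e$-positive for all real $q>0$.*

**Corollary 4.6.** *The chromatic symmetric function of every proper circular arc graph is $e$-positive.*

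*Proof.* Choose a family of arcs on the circle, none containing another, with the given intersection graph. Number them in the cyclic order of their starting points, and let $c_i$ be the number of starting points lying in the $i$-th arc. Then $1\le c_i\le n$, and $c_{i+1}\ge c_i-1$ because no arc contains another. Two arcs meet exactly when one contains the starting point of the other. So the graph underlies $\Gamma_A$ for the algebra with this Kupisch series, and Corollary 4.5 applies with $q=1$. ∎

**Remark 4.7.** The individual weights in Theorem 4.2 are in general rational functions of $v$, and only their sums over a fixed shape need be Laurent polynomials. The theorem therefore does not decide whether the $e$-coefficients of $X_A$ lie in $\mathbb N[q]$, or whether they are unimodal.
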